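\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\IET}{\mathrm{IET}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Poisson boundary of groups of interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the Poisson boundary of random walks on groups of interval exchange transformations with a space of gluing configurations of the circle. The result holds for finitely generated groups of rational rank at least three which contain the rotations by their angles. It covers all finitely supported symmetric generating measures, and for almost every choice of angles it covers all finitely supported non-degenerate measures. In these cases it answers a question of Juschenko, Matte Bon, Monod and de la Salle.
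\end{abstract}

\section{Introduction}

An interval exchange transformation cuts the circle $\T=\R/\Z$ into finitely many arcs $[a,b)$ and reassembles them by translations. These maps form a group, denoted $\IET$. For a finitely generated subgroup $G$, the differences $gx-x$ with $g\in G$ and $x\in\T$ generate a finitely generated subgroup $\Lambda$ of $\T$, the \emph{group of angles}. Its rank $d$ is the \emph{rational rank} of $G$.

Random walks on these groups were studied by Juschenko, Matte Bon, Monod and de la Salle \cite[Theorem 1.10]{JMBMdlS}. In rank one, finitely supported symmetric random walks have trivial Poisson boundary. If $d\ge3$ and $G$ strictly contains the rotation group $\Lambda$, then every finitely supported non-degenerate random walk has non-trivial boundary. The reason is that an interval exchange $g$ defines a finitely supported permutation $\tau_g$ of $\T$, which records the points that were side by side before $g$ was applied. Along a sample path $(w_n)$, the permutations $\tau_{w_n}$ converge pointwise to a \emph{final gluing configuration} $\tau_\infty$.

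It is much harder to prove that a final configuration gives the whole Poisson boundary than to prove that it is non-trivial. For lamplighter groups over $\Z^d$ the problem goes back to Kaimanovich and Vershik \cite{KV}. It was solved by Kaimanovich for walks with drift \cite{K}, by Erschler for $d\ge5$ \cite{Ers}, and by Lyons and Peres for $d\ge3$ \cite{LP}. Frisch and Silva treated general wreath products \cite{FS}, Silva treated lampshuffler groups \cite{SilLS}, and Brieussel, Tanaka and Zheng treated the discrete affine group of a tree \cite{BTZ}.

In all these examples, the place where the configuration is modified follows a path in a group or in a tree. In \cite{BTZ} the authors list several families where this structure is missing and the description of the boundary is open. Groups of interval exchanges are one of them, and for these groups the question was raised in \cite[Question 5.8]{JMBMdlS}.

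We say that $\Lambda$ is \emph{Diophantine} if it contains elements $\alpha_1,\dots,\alpha_r$ such that, for some $c>0$ and $0<\kappa<1$,
\begin{equation}\label{dioph}
\max_i\ \operatorname{dist}(q\alpha_i,\Z)\ge c\,q^{-\kappa}\quad\text{for all integers } q\ge1.
\end{equation}
This is a mild condition. By the Borel--Cantelli lemma, almost every pair $(\alpha_1,\alpha_2)$ satisfies it. By a theorem of Schmidt \cite[Chapter VI]{Sch}, so does every pair of algebraic numbers such that $1,\alpha_1,\alpha_2$ are rationally independent. A measure is \emph{non-degenerate} if its support generates the group as a semigroup.

\begin{theorem}\label{main}
Let $G<\IET$ be a finitely generated group of rational rank at least $3$ which contains the rotations by its group of angles $\Lambda$. Let $\mu$ be a finitely supported non-degenerate probability measure on $G$. Assume that $\mu$ is symmetric or that $\Lambda$ is Diophantine. Then the Poisson boundary of $(G,\mu)$ is the space of gluing configurations, endowed with the law of $\tau_\infty$.
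\end{theorem}

For instance, the theorem applies to every finitely supported non-degenerate measure on the group generated by the rotations of angles $2^{1/4}$, $2^{1/2}$, $2^{3/4}$, $1/4$ and the involution exchanging $[0,\frac14)$ and $[\frac14,\frac12)$. Every finitely generated subgroup of $\IET$ lies in a group where it applies to all such measures. Theorem \ref{precise} below is more general: it allows groups that do not contain the rotations, and walks with drift in any rank.

Let us describe the difficulty and the idea of the proof. The configuration is modified along the inverted orbit of the discontinuity points. This inverted orbit is not a path. For a symmetric walk, the points cut at times $n$ and $n+1$ are typically at distance of order $\sqrt n$ in $\Lambda$, which is also their distance from the origin. So the coarse trajectories used for wreath products are not available. To recover $w_n$ from $\tau_\infty$, one has to decide which cuts were made before time $n$. On a typical sample path the position of a cut reveals its age only up to a constant factor, and this leaves an uncertainty of order $n$ bits.

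We therefore work with sample paths that are not typical. The displacement of the points of the circle has a component common to all of them, given by a homomorphism $\chi:G\to\R^d$. We bias $\e^2n$ steps of the walk, just after time $n$, by an amount of order $n^{-1/2}$. This pushes almost all the later cuts far away from the earlier ones at once. The bias has bounded density in $L^2$, so the separation also occurs for the original walk, with a probability that is small but independent of $n$. Such a probability is enough for the criterion of Lyons and Peres \cite{LP}, from whom we take this use of rare events. The main estimate, Proposition \ref{diffusive}, shows that the bias moves the points together while their individual fluctuations stay diffusive.

The identification has the following consequence.

\begin{proposition}\label{cont}
Let $G$ and $\mu$ be as in Theorem \ref{main}. On the set of probability measures with the same support as $\mu$, the asymptotic entropy is continuous at $\mu$.
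\end{proposition}

Our method needs $\chi\neq0$, so it does not apply to perfect subgroups of $\IET$. It also leaves out some non-symmetric measures of zero drift when $\Lambda$ is not Diophantine; see Remark \ref{limits}.

The paper is organized as follows. Section \ref{groups} introduces the homomorphism $\chi$ and the gluing configurations. Section \ref{orbits} estimates the motion of a point of the circle. Section \ref{PB} constructs the traps and proves Theorem \ref{main}. Section \ref{entropy} proves Proposition \ref{cont}.

\section{Groups of interval exchanges}\label{groups}

\subsection{Generalities}
Let $G<\IET$ be finitely generated, acting on $\T$ on the left, with group of angles $\Lambda$ of rank $d\ge1$. Let $S$ be a finite set generating $G$ as a semigroup. Fix a finite generating set $L$ of $\Lambda$, and a homomorphism $\lambda\mapsto[\lambda]$ from $\Lambda$ onto $\Z^d$ with finite kernel. We write $|\cdot|$ for the Euclidean norm of $\R^d$.

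The \emph{displacement field} of $g\in G$ is the step function $b_g(x)=[gx-x]$. It satisfies $b_{gh}=b_g\circ h+b_h$. Interval exchanges preserve Lebesgue measure, so
\[
\chi(g)=\int_\T b_g(x)\,dx
\]
defines a homomorphism $\chi:G\to\R^d$. It is a form of the Sah--Arnoux--Fathi invariant.

We call $G$ \emph{wide} if there is a finite set $F\subset G$ such that $x+\lambda\in Fx$ for all $x\in\T$ and $\lambda\in L$. If $G$ contains the rotations by $\Lambda$, then it is wide and $\chi\ne0$, because $\chi$ sends the rotation of angle $\lambda$ to $[\lambda]$.

For finitely supported functions $f$ on $\T$, all $\ell^p$-norms are taken with respect to counting measure. We put
\[
\|\nabla f\|_p=\sum_{\lambda\in L}\|f(\cdot+\lambda)-f\|_p .
\]
Each $g\in G$ has finitely many angles, hence
\begin{equation}\label{upper}
\|f\circ g-f\|_1\le C_g\|\nabla f\|_1 .
\end{equation}
If $G$ is wide, then $|f(x+\lambda)-f(x)|\le\sum_{g\in F}|f(gx)-f(x)|$ for $\lambda\in L$. Writing the elements of $F$ as words in $S$, we get
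\begin{equation}\label{lower}
\|\nabla f\|_p\le C\sum_{s\in S}\|f\circ s-f\|_p,\qquad p=1,2 .
\end{equation}

\subsection{Notion of gluing configuration}
The following construction comes from \cite{JMBMdlS}. For $g\in\IET$, let $\tilde g$ be the left-continuous bijection that agrees with $g$ away from the discontinuities. The map $g\mapsto\tilde g$ is a homomorphism. Put
\[
\tau_g=\tilde g\,g^{-1}.
\]
This is a finitely supported permutation of $\T$. The equality $\tau_g(y)=z$ means that the right side of $y$ and the left side of $z$ were adjacent before $g$ was applied.

Let $\Sigma$ be the union of $\{0\}$ and of the supports of $\tau_s$ for $s\in S$, and let $X=\Sigma+\Lambda$. Choose a base point in each of the finitely many cosets of $\Lambda$ that form $X$. For $y\in X$ with base point $o$, put $|y|=|[y-o]|$. The ball $B(R)=\{y\in X:|y|\le R\}$ has at most $CR^d$ points for $R\ge1$.

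A \emph{gluing configuration} is an injective map $\tau:X\to X$. Its support is $\supp\tau=\{y:\tau(y)\ne y\}$. We give the space $\mathcal C$ of gluing configurations the topology of pointwise convergence and the action $g\cdot\tau=\tilde g\tau g^{-1}$. Then $g\cdot\tau_h=\tau_{gh}$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item If $s\in S$ and $y\notin g\Sigma$, then $\tau_{gs}(y)=\tau_g(y)$.
\item If $g\in S^n$ with $n\ge1$, then $\supp\tau_g\cup\{g(0)\}\subset B(Cn)$.
\item An element $g\in G$ is determined by $\tau_g$ and $g(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from $\tau_{gs}=\tilde g\tau_sg^{-1}$. The second follows from the first by induction, since generators move the points of $X$ by bounded distances. If $\tau_g=\tau_h$, then $k=h^{-1}g$ satisfies $\tilde k=k$, so $k$ is a rotation. If moreover $g(0)=h(0)$, this rotation is trivial.
\end{proof}

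\section{Random walks on the orbits}\label{orbits}

In this section $G$ is wide, $\chi\ne0$, and $\mu$ is a probability measure with support $S$ such that $\mu(e)\ge1/2$. The constants $C,c>0$ depend only on $G$ and $\mu$, unless stated otherwise.

Fix $g_0\in S$ with $\chi_0:=\chi(g_0)\neq0$. For $0\le\theta\le1/4$, define the biased measure
\[
\mu_\theta=\mu+\theta(\delta_{g_0}-\delta_e).
\]
It has support $S$ and satisfies $\mu_\theta\ge\mu/2$. The \emph{$\mu_\theta$-chain} from $x\in\T$ is $Z_k=y_k\cdots y_1x$, where the $y_i$ are independent of law $\mu_\theta$. For each fixed $k$, the point $y_1\cdots y_kx$ has the same law as $Z_k$.

\subsection{The local drift}
The \emph{local drift} of $\mu$ is $b_\mu=\sum_g\mu(g)b_g$. Its mean $\chi(\mu)=\sum_g\mu(g)\chi(g)$ is the \emph{drift}. We call $\mu$ \emph{centered} if $\sum_g\mu(g)\phi(g)=0$ for every homomorphism $\phi:G\to\R$. Symmetric measures are centered.

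For a bounded function $v:\T\to\R^d$, let $\|v\|_*\in[0,\infty]$ be the least constant such that
\[
\Big|\sum_xf(x)v(x)\Big|\le\|v\|_*\|\nabla f\|_1
\]
for all finitely supported $f:\T\to\R$. We say that $v$ is a \emph{divergence} if $\|v\|_*<\infty$. By a change of variables and (\ref{upper}), for $u$ bounded, $g\in G$ and $\lambda\in\Lambda$,
\begin{equation}\label{cob}
\|u\circ g-u\|_*\le C_g\|u\|_\infty,\qquad
\|u(\cdot+\lambda)-u\|_*\le|\lambda|_L\|u\|_\infty,
\end{equation}
where $|\lambda|_L$ is the word length with respect to $L$.

\begin{lemma}\label{div}
Let $v:\T\to\R^d$ be a step function of mean zero.
\begin{enumerate}
\item For every $\eta>0$ we can write $v=v'+v''$, where $v'$ is a divergence and $\|v''\|_\infty\le\eta$.
\item If $\Lambda$ is Diophantine, then $v$ is a divergence.
\item If $\mu$ is centered, then $b_\mu$ is a divergence.
\end{enumerate}
\end{lemma}

The second statement uses the passage from discrepancy bounds to bounded flows that appears in circle squaring; see \cite{MU}.

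\begin{proof}
(1) Take an irrational $\lambda\in\Lambda$ and put $v''=\frac1N\sum_{j<N}v(\cdot+j\lambda)$. By equidistribution, $v''\to0$ uniformly as $N\to\infty$. By (\ref{cob}), $v-v''$ is a divergence.

(2) Let $\alpha_1,\dots,\alpha_r$ and $\kappa$ be as in (\ref{dioph}). Choose $1<a<1/\kappa$ and an integer $p\ge a/(1-a\kappa)$. Let $\nu_R$ be the law of the sum of $p$ independent copies of $\sum_ij_i\alpha_i$, where the $j_i$ are independent and uniform in $\{0,\dots,R-1\}$. Summing geometric series gives $|\hat\nu_R(q)|\le(Cq^\kappa/R)^p$ for $q\ge1$. The Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN}, applied with the frequencies up to $R^a$, shows that $\nu_R$ has discrepancy at most
\[
C\big(R^{-a}+R^{(a\kappa-1)p}\big)\le CR^{-a}.
\]
So the operator $A_Ru=\int u(\cdot+t)\,d\nu_R(t)$ satisfies $\|A_Rv\|_\infty\le C_vR^{-a}$.

Put $v_0=v$ and $v_j=A_{2^j}v_{j-1}$. The operators $A_R$ are commuting contractions, so $\|v_j\|_\infty\le C_v2^{-aj}$. By (\ref{cob}),
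\[
\|v_{j-1}-v_j\|_*\le C2^j\|v_{j-1}\|_\infty\le C_v2^{(1-a)j}.
\]
These bounds are summable and $v_j\to0$ uniformly. Hence $\|v\|_*<\infty$.

(3) Let $W$ be the vector space of bounded functions $\T\to\R^d$ modulo divergences. By (\ref{cob}) and the identity $b_{gh}=b_g\circ h+b_h$, the map $g\mapsto b_g$ is a homomorphism from $G$ to $W$. As $\mu$ is centered, every linear form on $W$ vanishes on the class of $b_\mu$.
\end{proof}

\subsection{Transition probabilities and entropy}

\begin{lemma}\label{heat}
Let $y_1,\dots,y_k$ be independent, with $y_i$ of law $\mu_{\theta_i}$. Then for all $x,y\in\T$,
\[
\Pr(y_1\cdots y_kx=y)\le Ck^{-d/2}.
\]
The constant $C$ depends on $\mu$ only through $S$ and a lower bound for $\min_S\mu$.
\end{lemma}

\begin{proof}
This is Nash's argument. Let $\nu=\mu_\theta$ and $Pf=\sum_g\nu(g)f\circ g^{-1}$. Since $e\in S$, inequality (\ref{lower}) gives
\[
\|f\|_2^2-\|Pf\|_2^2=\frac12\sum_{g,h}\nu(g)\nu(h)\|f\circ g^{-1}-f\circ h^{-1}\|_2^2\ge c\|\nabla f\|_2^2 .
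\]
If $f$ is a probability on a coset of $\Lambda$, the Nash inequality for $\Lambda$ gives $\|\nabla f\|_2^2\ge c\|f\|_2^{2+4/d}$; see \cite[Section 14]{Woess}. So the squared $\ell^2$-norms $a_j$ of the successive laws of a point satisfy $a_{j+1}\le a_j-ca_j^{1+2/d}$. It follows that $a_j\le Cj^{-d/2}$.

The same bound holds for the inverse increments. Cut the product $y_1\cdots y_k$ in the middle and apply the Cauchy--Schwarz inequality.
\end{proof}

Let $p_k$ be the law of the $\mu_\theta$-chain at time $k$, and let $H_k$ be its Shannon entropy.

\begin{lemma}\label{grad}
For all $k\ge0$, we have $\|\nabla p_k\|_1^2\le C(H_{k+1}-H_k)$.
\end{lemma}

\begin{proof}
The measure $p_{k+1}$ is the $\mu_\theta$-average of the measures $p_k\circ g^{-1}$, and all of these have entropy $H_k$. Write $D$ for relative entropy. By Pinsker's inequality,
\[
H_{k+1}-H_k=\sum_g\mu_\theta(g)D(p_k\circ g^{-1}\,\|\,p_{k+1})\ge c\sum_{g\in S}\|p_k\circ g^{-1}-p_{k+1}\|_1^2 .
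\]
Comparing each $s\in S$ with $e$ gives $\|p_k\circ s-p_k\|_1^2\le C(H_{k+1}-H_k)$. Now apply (\ref{lower}).
\end{proof}

\subsection{Displacement of a point}
The next proposition says that a small bias translates every point by the same amount, up to diffusive fluctuations. It is essential that $C$ does not depend on the bias. The proof adapts the moment bound of Nash \cite{Nash}. See \cite{KT} for its use with divergence-free drifts, and \cite{Mat} for related estimates on centered walks.

\begin{proposition}\label{diffusive}
Assume that $d\ge2$ and that $b_\mu$ is a divergence. There is a constant $C$ with the following property. For every $\eta>0$ there is $\theta(\eta)>0$ such that, for $0\le\theta\le\theta(\eta)$, the $\mu_\theta$-chain from any $x\in\T$ satisfies
\[
\E\,\big|[Z_k-x]-k\theta\chi_0\big|\le C\sqrt k+\eta\theta k\qquad\text{for all }k\ge0.
\]
\end{proposition}

\begin{proof}
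By Lemma \ref{div}(1), write $b_{g_0}-\chi_0=v'+v''$ with $v'$ a divergence and $\|v''\|_\infty\le\eta/3$. Choose $\theta(\eta)\le1/4$ so that $\theta(\eta)\|v'\|_*\le1$. Then $v=b_\mu+\theta v'$ satisfies $\|v\|_*\le C$, with $C$ independent of $\eta$ and $\theta$.

For $y\in\R^d$ and $z\in x+\Lambda$, put
\[
\varphi(y)=\sqrt{1+|y|^2},\qquad Y_k(z)=[z-x]-k\theta\chi_0,\qquad M_k=\E\,\varphi(Y_k(Z_k)).
\]
It suffices to bound $M_k$ for $k\ge1$. The vector $u(y)=y/\varphi(y)$ has norm at most $1$, and
\begin{equation}\label{taylor}
\varphi(y+h)\le\varphi(y)+\langle u(y),h\rangle+\frac{|h|^2}{2\varphi(y)},\qquad
|u(y+h)-u(y)|\le\frac{2|h|}{\varphi(y)} .
\end{equation}
We also have
\begin{equation}\label{inverse}
\E\,\frac1{\varphi(Y_k(Z_k))}\le\frac C{\sqrt k}.
\end{equation}
Indeed, the points where $\varphi(Y_k(z))>\sqrt k$ contribute at most $k^{-1/2}$. By Lemma \ref{heat} and since $d\ge2$, the others contribute at most $Ck^{-d/2}k^{(d-1)/2}$.

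The increment $h=Y_{k+1}(Z_{k+1})-Y_k(Z_k)$ is bounded. Given $Z_k=z$, its mean is $v(z)+\theta v''(z)$. Consider the vector-valued function $f(z)=p_k(z)u(Y_k(z))$. By (\ref{taylor}) and (\ref{inverse}), each coordinate $f_i$ satisfies $\|\nabla f_i\|_1\le C\|\nabla p_k\|_1+Ck^{-1/2}$. Using (\ref{taylor}) and (\ref{inverse}) again, then the bound on $\|v\|_*$ and Lemma \ref{grad}, we obtain
\begin{align}
M_{k+1}-M_k&\le\sum_z\langle f(z),v(z)\rangle+\frac{\eta\theta}3+\frac C{\sqrt k}\notag\\
&\le C\sqrt{H_{k+1}-H_k}+\frac C{\sqrt k}+\frac{\eta\theta}3.\label{step}
\end{align}

The entropy satisfies
\begin{equation}\label{sandwich}
\frac d2\log k-C\le H_k\le d\log M_k+C .
\end{equation}
The lower bound follows from Lemma \ref{heat}. The upper bound is Gibbs' inequality for the weights $\exp(-\varphi(Y_k(z))/M_k)$, whose sum is at most $CM_k^d$.

Let $K$ be a power of $2$ and put $N=\max_{1\le k\le K}M_k/\sqrt k$, so that $N\ge1$. If $2^{i+1}\le K$, then (\ref{sandwich}) gives $H_{2^{i+1}}-H_{2^i}\le d\log N+C$. By the Cauchy--Schwarz inequality,
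\[
\sum_{2^i\le j<2^{i+1}}\sqrt{H_{j+1}-H_j}\le C\sqrt{2^i(1+\log N)} .
\]
Summing (\ref{step}), we get $M_k\le C\sqrt{k(1+\log N)}+\eta\theta k/3$ for $1\le k\le K$. Therefore
\[
N\le C\sqrt{1+\log N}+\tfrac13\eta\theta\sqrt K .
\]
The first term on the right is at most $N/2+C'$, so $N\le 2C'+\frac23\eta\theta\sqrt K$. Given $k$, choose $K$ with $k\le K<2k$. Then $M_k\le N\sqrt k\le2C'\sqrt k+\eta\theta k$.
\end{proof}

For walks with drift, a law of large numbers will be enough.

\begin{proposition}\label{ballistic}
For every $\eta>0$ there are $C_\eta,c_\eta>0$ such that the $\mu$-chain from any $x\in\T$ satisfies
\[
\Pr\big(|[Z_k-x]-k\chi(\mu)|>\eta k\big)\le C_\eta e^{-c_\eta k}.
\]
\end{proposition}

\begin{proof}
Write $b_\mu-\chi(\mu)=v'+v''$ with $v'$ a divergence and $\|v''\|_\infty\le\eta/4$. For $m\ge2$, the measure $p_m$ is supported on at most $Cm^d$ points, so $H_m\le C\log m$. By Lemma \ref{grad} and the Cauchy--Schwarz inequality,
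\[
\big|\E[Z_m-x]-m\chi(\mu)\big|\le\|v'\|_*\sum_{k<m}\|\nabla p_k\|_1+\frac{\eta m}4
\le C\|v'\|_*\sqrt{m\log m}+\frac{\eta m}4 .
\]
Fix $m$ so that this is at most $\eta m/2$, for every starting point. Cut time into blocks of length $m$. The displacements over the blocks are bounded, and their conditional means are within $\eta m/2$ of $m\chi(\mu)$. Azuma's inequality gives the claim.
\end{proof}

\section{The Poisson boundary of groups of interval exchanges}\label{PB}

\subsection{Poisson boundary}
Let $w_n=x_1\cdots x_n$ be the right random walk with independent increments of law $\mu$, and let $\Pr$ be the law of its trajectory. The Poisson boundary is the space of trajectories with the $\sigma$-field $\mathcal I$ of shift-invariant events. It represents the bounded $\mu$-harmonic functions \cite{KV}. We use the following form of Kaimanovich's conditional entropy criterion \cite{Khyp}, which is called the Trap criterion in \cite{BTZ}.

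\begin{theorem}[{\cite[Corollary 2.3]{LP}}]\label{trap}
Let $\mu$ be a non-degenerate measure of finite entropy, and let $\mathcal A\subset\mathcal I$ be a $G$-invariant $\sigma$-field. Suppose that for every $\delta>0$ there are $\mathcal A$-measurable random finite sets $D_n\subset G$ such that $|D_n|\le e^{\delta n}$ for all large $n$, and
\[
\limsup_{n\to\infty}\Pr(w_n\in D_n)>0 .
\]
Then $\mathcal A=\mathcal I$ modulo null sets.
\end{theorem}

The value of the upper limit is allowed to depend on $\delta$.

\subsection{Description of the Poisson boundary: Main result}

\begin{theorem}\label{precise}
Let $G<\IET$ be a finitely generated wide group with $\chi\ne0$. Let $\mu$ be a finitely supported non-degenerate probability measure on $G$. Assume one of the following:
\begin{itemize}
\item[(A)] $\chi(\mu)\ne0$;
\item[(B)] $d\ge3$ and $\mu$ is centered;
\item[(C)] $d\ge3$ and $\Lambda$ is Diophantine.
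\end{itemize}
Then $\tau_{w_n}$ converges almost surely in $\mathcal C$. If $\nu$ is the law of the limit $\tau_\infty$, then $(\mathcal C,\nu)$ is the Poisson boundary of $(G,\mu)$. Equivalently, every bounded $\mu$-harmonic function has the form
\[
g\mapsto\int_{\mathcal C}\Phi(g\cdot\tau)\,d\nu(\tau),\qquad \Phi\in L^\infty(\mathcal C,\nu).
\]
\end{theorem}

Replacing $\mu$ by $(\mu+\delta_e)/2$ only inserts pauses in the trajectory. It does not change the hypotheses, the harmonic functions, or the existence and the law of $\tau_\infty$. So we assume $\mu(e)\ge1/2$, and we use Section \ref{orbits} with $S=\supp\mu$. By Lemma \ref{div}, we are in one of two cases:
\begin{itemize}
\item the \emph{ballistic case}, where $\chi(\mu)\neq0$;
\item the \emph{diffusive case}, where $d\ge3$ and $b_\mu$ is a divergence.
\end{itemize}
By Proposition \ref{ballistic} in the first case and Lemma \ref{heat} in the second,
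\begin{equation}\label{transient}
\Pr(w_k\sigma=y)\le C_y\,k^{-3/2}\qquad(\sigma\in\Sigma,\ y\in X,\ k\ge1).
\end{equation}
By the Borel--Cantelli lemma, each $y\in X$ lies in $w_k\Sigma$ for only finitely many $k$. By Lemma \ref{rules}(1), the sequence $\tau_{w_n}(y)$ is eventually constant. This defines $\tau_\infty$, as in \cite{JMBMdlS}. It is a shift-invariant and $G$-equivariant function of the trajectory, so it generates a $G$-invariant $\sigma$-field $\mathcal A\subset\mathcal I$.

We split the inverted orbit of $\Sigma$ into its early and late parts:
\[
O_n^-=\bigcup_{0\le k<n}w_k\Sigma,\qquad O_n^+=\bigcup_{k\ge n}w_k\Sigma,\qquad O=O_n^-\cup O_n^+ .
\]
Lemma \ref{rules}(1) gives
\begin{equation}\label{split}
\supp\tau_{w_n}\subset O_n^-,\qquad \supp\tau_\infty\subset O,\qquad \tau_{w_n}=\tau_\infty\ \text{outside } O_n^+ .
\end{equation}

\subsection{Construction of the traps}
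Fix $0<\e<1/2$. Constants denoted by $C$ do not depend on $\e$ or $n$. Put
\[
\rho=\begin{cases}n|\chi(\mu)|&\text{in the ballistic case,}\\ \e^{-2}\sqrt n&\text{in the diffusive case,}\end{cases}
\qquad B_j=B(4^j\rho)\quad(j\ge0).
\]
We say that a trajectory is \emph{separated at time $n$} if the following conditions hold:
\begin{itemize}
\item[(a)] $|O_n^+\cap B_0|\le\e n$;
\item[(b)] $|O_n^-\setminus B_j|\le2^{-j}\e n$ for all $j\ge0$;
\item[(c)] $|O\cap B_j|\le32^j\e^{-5}n$ for all $j\ge0$;
\item[(d)] $|O_n^-\cap O_n^+|\le n^{3/4}$.
\end{itemize}
Denote this event by $\mathcal E_n$.

\begin{lemma}\label{traps}
There are $\mathcal A$-measurable finite sets $D_n\subset G$ such that $w_n\in D_n$ on $\mathcal E_n$, and such that, for all large $n$,
\[
|D_n|\le\exp\big(C\e\log(1/\e)\,n\big).
\]
\end{lemma}

\begin{proof}
Let $T=\supp\tau_\infty$. If $|T\cap B_j|>32^j\e^{-5}n$ for some $j$, put $D_n=\emptyset$. Otherwise, call a subset $V\subset T$ \emph{admissible} if
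\[
|(T\cap B_0)\setminus V|\le\e n\qquad\text{and}\qquad|V\setminus B_j|\le2^{-j}\e n\quad\text{for all }j\ge0 .
\]
Admissible sets are finite. Let $\tau^V$ be the map equal to $\tau_\infty$ on $V$ and to the identity elsewhere. Let $D_n$ be the set of $g\in S^n$ such that, for some admissible $V$, the maps $\tau_g$ and $\tau^V$ differ at no more than $n^{3/4}$ points. This set is a measurable function of $\tau_\infty$.

Suppose that $\mathcal E_n$ holds. By (c) and (\ref{split}), we are not in the first case. By (a), (b) and (\ref{split}), the set $V=T\cap O_n^-$ is admissible. Outside $O_n^-$, both $\tau_{w_n}$ and $\tau^V$ are the identity. On $O_n^-\setminus O_n^+$, both agree with $\tau_\infty$. So (d) gives $w_n\in D_n$.

It remains to count. For real numbers $0<m\le N$, a set with at most $N$ elements has at most $(eN/m)^m$ subsets of size at most $m$. We apply this to $(T\cap B_0)\setminus V$ and to each set $V\cap(B_{j+1}\setminus B_j)$. The number of admissible sets is then at most
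\[
(e\,\e^{-6})^{\e n}\prod_{j\ge0}\big(32e\cdot64^j\e^{-6}\big)^{2^{-j}\e n}\le\exp\big(C\e\log(1/\e)\,n\big).
\]
Fix $V$. By Lemma \ref{rules}(2), the permutation $\tau_g$ is supported in $B(Cn)$. So it is determined by its values at the points of $B(Cn)$ where it differs from $\tau^V$. These points and values can be chosen in at most $\exp(Cn^{3/4}\log n)$ ways. Finally, $g$ is determined by $\tau_g$ and by $g(0)\in B(Cn)$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{precise}}

\begin{lemma}\label{positive}
For every sufficiently small $\e>0$, we have $\liminf_{n}\Pr(\mathcal E_n)>0$.
\end{lemma}

\begin{proof}
A point of $O_n^-\cap O_n^+$ has the form $w_k\sigma=w_l\sigma'$, with $k<n\le l$ and $\sigma,\sigma'\in\Sigma$. Then $x_{k+1}\cdots x_l\sigma'=\sigma$. By (\ref{transient}),
\begin{equation}\label{overlap}
\E\,|O_n^-\cap O_n^+|\le C\sum_{k<n\le l}(l-k)^{-3/2}\le C\sqrt n .
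\end{equation}
So (d) fails with probability at most $Cn^{-1/4}$.

\medskip\noindent\emph{The ballistic case.}
By Proposition \ref{ballistic} and the Borel--Cantelli lemma, almost surely $|w_k\sigma|=k|\chi(\mu)|+o(k)$ for all $\sigma\in\Sigma$. Hence $O_n^+\cap B_0$ and $O_n^-\setminus B_0$ have $o(n)$ points. Moreover, for large $n$ we have $O_n^-\subset B_1$, and $|O\cap B_j|\le C4^jn$ for all $j$. For small $\e$, it follows that $\Pr(\mathcal E_n)\to1$.

\medskip\noindent\emph{The diffusive case.}
Let $M$ be a large constant, to be chosen in terms of $\e$. Put
\[
m=\lceil\e^2n\rceil,\qquad\theta=M\sqrt n/m .
\]
Note that $\theta\to0$ as $n\to\infty$. Let $\Q$ be the law of the trajectory with independent increments, where $x_{n+1},\dots,x_{n+m}$ have law $\mu_\theta$ and all others have law $\mu$. We first show that $\Q(\mathcal E_n)\ge1/2$ for large $n$.

Lemma \ref{heat} applies under $\Q$. So (\ref{overlap}) still holds under $\Q$, and (d) fails with probability tending to $0$.

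For (c), the same lemma and the assumption $d\ge3$ give, for $R\ge1$,
\[
\E_\Q|O\cap B(R)|\le C\sum_{k\ge1}\min\{1,R^dk^{-d/2}\}\le CR^2 .
\]
Thus $\E_\Q|O\cap B_j|\le C16^j\e^{-4}n$. By Markov's inequality and a union bound over $j$, condition (c) fails with probability at most $C\e$.

For (b), the first $n$ increments have law $\mu$. Proposition \ref{diffusive} with zero bias gives $\E_\Q|w_k\sigma|\le C\sqrt n$ for $k<n$. Thus
\[
\E_\Q|O_n^-\setminus B_j|\le Cn\frac{\sqrt n}{4^j\rho}=C4^{-j}\e^2n,
\]
and (b) fails with probability at most $C\e$.

The bias is needed for (a). We divide the times $k\ge n$ into three ranges. The times $n\le k<n+m$ contribute at most $Cm$ points to $O_n^+$. Next, by Lemma \ref{heat},
\[
\sum_{k>Jn}\Q(w_k\sigma\in B_0)\le C\rho^d\sum_{k>Jn}k^{-d/2}\le C\e^{-2d}J^{1-d/2}n .
\]
We fix $J=J(\e)\ge2$ so that the right side is at most $\e^2n$.

Finally, let $n+m\le k\le Jn$. The point $w_k\sigma$ is obtained by applying to $\sigma$, in turn, the three independent elements
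\[
x_{n+m+1}\cdots x_k,\qquad x_{n+1}\cdots x_{n+m},\qquad x_1\cdots x_n .
\]
Proposition \ref{diffusive} is uniform in the starting point, so it applies to each of the three displacements. Only the second is biased, and $m\theta=M\sqrt n$. Hence, for any fixed $\eta>0$ and $M$, and all large $n$,
\[
\E_\Q\big|[w_k\sigma-\sigma]-M\sqrt n\,\chi_0\big|\le C\sqrt{Jn}+\eta M\sqrt n .
\]
Suppose that $M\ge4\e^{-2}/|\chi_0|$ and that $n$ is large. If $w_k\sigma\in B_0$, then the norm on the left is at least $M\sqrt n\,|\chi_0|/2$. Markov's inequality gives
\[
\Q(w_k\sigma\in B_0)\le\frac2{|\chi_0|}\Big(\frac{C\sqrt J}M+\eta\Big).
\]
We choose $\eta$ small and $M$ large, in terms of $\e$ only, so that this is at most $\e^2/J$.

Adding the three ranges gives $\E_\Q|O_n^+\cap B_0|\le C\e^2n$. So (a) fails with probability at most $C\e$. Altogether, $\Q(\mathcal E_n)\ge1-C\e-o(1)$, which is at least $1/2$ for small $\e$ and large $n$.

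We now return to the original walk. The two laws differ in $m$ independent coordinates, so
\[
\E\Big[\Big(\frac{d\Q}{d\Pr}\Big)^2\Big]
=\Big(1+\frac{\theta^2}{\mu(e)}+\frac{\theta^2}{\mu(g_0)}\Big)^m
\le\exp(C\theta^2m)\le\exp(CM^2\e^{-2}).
\]
By the Cauchy--Schwarz inequality,
\[
\Pr(\mathcal E_n)\ge\Q(\mathcal E_n)^2\exp(-CM^2\e^{-2})\ge\tfrac14\exp(-CM^2\e^{-2}).
\]
This lower bound does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{precise}]
Given $\delta>0$, choose $\e$ so small that Lemma \ref{positive} applies and $C\e\log(1/\e)\le\delta$. The sets $D_n$ of Lemma \ref{traps} then satisfy the assumptions of Theorem \ref{trap}. Hence $\mathcal A=\mathcal I$, which proves Theorem \ref{precise}.

A group as in Theorem \ref{main} is wide and has $\chi\neq0$. Its measure $\mu$ satisfies (B) or (C), so Theorem \ref{main} follows.
\end{proof}

\begin{remark}\label{limits}
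For wide groups of rank at least $3$, Lemma \ref{heat} gives the convergence of $\tau_{w_n}$ for every finitely supported non-degenerate $\mu$. Among these walks, our proof leaves two cases undecided. The first is when $\chi$ vanishes on $G$, so that there is no common motion to bias. The second is when $\chi(\mu)=0$ and $b_\mu$ is not a divergence, so that we have no diffusive estimate. This can only happen if $\mu$ is not centered and $\Lambda$ is not Diophantine.
\end{remark}

\section{Continuity of the asymptotic entropy}\label{entropy}

The asymptotic entropy is $h(\mu)=\lim_nH(\mu^{*n})/n=\inf_nH(\mu^{*n})/n$. Silva showed that continuity of $h$ follows from continuity of the harmonic measure on a model of the Poisson boundary \cite{SilCont}. We give the short argument in our setting.

\begin{proof}[Proof of Proposition \ref{cont}]
Passing to $(\mu+\delta_e)/2$ divides $h$ by two. So we may consider only measures $\mu'$ with a fixed support $S$ and with $\mu'(e)\ge1/2$. As an infimum of continuous functions, $h$ is upper semicontinuous on this set.

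Let $I(\mu')$ be the mutual information between $x_1$ and $\tau_\infty$ for the $\mu'$-walk. The asymptotic entropy is the mutual information between $x_1$ and the Poisson boundary \cite{KV}. Hence $I(\mu')\le h(\mu')$, and Theorem \ref{main} gives $I(\mu)=h(\mu)$.

Let $A\subset X$ be finite. By Lemmas \ref{rules} and \ref{heat},
\[
\Pr\big(\tau_\infty|_A\ne\tau_{w_n}|_A\big)\le C|A|\,n^{-1/2},
\]
uniformly for $\mu'$ near $\mu$. So the joint law of $x_1$ and $\tau_\infty|_A$ is continuous at $\mu$ in total variation. Since $x_1$ takes finitely many values, their mutual information is also continuous at $\mu$. Taking the supremum over $A$ shows that $I$ is lower semicontinuous at $\mu$. Therefore
\[
\liminf_{\mu'\to\mu}h(\mu')\ge\liminf_{\mu'\to\mu}I(\mu')\ge I(\mu)=h(\mu).\qedhere
\]
\end{proof}

\end{document}
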